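\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\B}{\mathbf B}
\newcommand{\h}{\mathbf h}
\newcommand{\dd}{\mathbf d}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\epsilon}
\newcommand{\hot}{\widehat\otimes}
\newcommand{\Dc}{D_{\mathrm{cris}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\val}{val}
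\DeclareMathOperator{\Sp}{Sp}

\title[Non-criticality of almost all classical points]{Non-criticality of almost all classical points\\ on definite unitary eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F33 (11F80, 11F55)}

\begin{document}
\begin{abstract}
We show that $100\%$ of the automorphic representations of fixed level on a definite unitary group in $n\geq 3$ variables, ordered by weight, have only non-critical refinements at $p$. We assume the Taylor--Wiles hypotheses and that $p$ is totally split, but nothing about slopes. More generally, a fixed polynomial relation between the crystalline Frobenius and the Hodge filtration holds for a proportion $O(H^{-1}\log^C H)$ of the representations of weight at most $H$. Consequently the eigenvariety is \'etale over weight space at almost all of its crystalline classical points.
\end{abstract}
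\maketitle

\section{Introduction}
Fix an odd prime $p$. The geometry of a definite unitary eigenvariety at a classical point is governed by the relative position of two flags on $\Dc$: the Hodge filtration and the Frobenius-stable flag given by the refinement. The point is non-critical when the flags are opposite. At regular points of this kind, Chenevier proved \'etaleness of the weight map \cite{Ch}. At critical points, Bergdall bounded the tangent space in terms of the relative position \cite{Be}, and Breuil, Hellmann and Schraen found local models and singularities \cite{BHS3}.

These results do not say which positions occur. One expects a critical point to have a global explanation, such as complex multiplication. For elliptic modular forms this is the open question of Coleman and Greenberg, which Ghate and Vatsal answered in Hida families under residual hypotheses \cite{GV}. Much less is known in higher rank. Chenevier singled out the automorphic representations all of whose refinements are non-critical, and the same condition is a hypothesis in Ding's work on Hodge parameters \cite{Di}. Yet Hellmann, Margerin and Schraen point out that there was no way to guarantee that a given deformation space contains even one such representation \cite[Introduction]{HMS}.

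In this article we prove that almost all automorphic representations have this property, with a power saving. The same proof applies to any fixed algebraic relation between Frobenius and the Hodge filtration.

\subsection{Period relations for automorphic representations}\label{ss:setting}
Let $n\geq 3$. Let $F/F^+$ be a CM extension, unramified at all finite places, such that $p$ splits completely in $F$. Let $\mathbf G$ be a unitary group in $n$ variables over $F^+$ which is split over $F$, compact at infinity and quasi-split at all finite places. Choose a place $\tilde v$ of $F$ over each place $v\mid p$ of $F^+$, so that $\mathbf G(F_v^+)\simeq\GL_n(\Q_p)$, and put $K_p=\prod_{v\mid p}\GL_n(\Z_p)$. Fix a sufficiently small tame level $U^p=\prod U_w$, hyperspecial at the inert places.

An automorphic representation $\pi$ of level $U^pK_p$ has a Galois representation $\rho_\pi:G_F\to\GL_n(\bar\Q_p)$. Its restriction $\rho_{\pi,\tilde v}$ is crystalline, with Hodge--Tate weights $h_{1,v}<\dots<h_{n,v}$ determined by $\pi_\infty$ (see \cite[\S4.1]{Be}). We call $\h=(h_{i,v})$ the weight of $\pi$, and we put
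\[
H=H(\h)=\max(3,\max_{i,v}|h_{i,v}|),\qquad d=\frac{n(n-1)}2,\qquad \dd=[F^+:\Q]\,d .
\]
Fix a residual representation $\bar\rho$ that occurs in level $U^pK_p$. We make the Taylor--Wiles hypothesis that $\bar\rho$ is absolutely irreducible and $\bar\rho(G_{F(\zeta_p)})$ is adequate. Nothing is assumed about $\bar\rho$ locally at $p$.

Let $\cA(\h)$ be the set of $\pi$ of level $U^pK_p$ and weight $\h$ with residual representation $\bar\rho$. When it is non-empty and the gaps $h_{i+1,v}-h_{i,v}$ are comparable to $H$, it has $\gg H^{\dd}$ elements (Proposition \ref{prop:lower}).

Write $B^+$ and $B^-$ for the upper and lower triangular subgroups of $\GL_n$.

\begin{definition}
A \emph{period relation} is a non-zero polynomial $P(A,a)$ over $\bar\Q_p$ in two $n\times n$ matrices which is homogeneous in $A$ and satisfies
\[
P(\gamma A\gamma^{-1},\gamma ab)=\psi(\gamma,b)P(A,a)
\]
for a character $\psi$ of $\GL_n\times B^-$. A crystalline representation of $G_{\Q_p}$ with weights $h_1<\dots<h_n$ \emph{satisfies} $P$ if $P(A,a)=0$. Here $A$ is the matrix of $\varphi$ in a basis of $\Dc$, and $a$ is an invertible matrix whose last $n-i+1$ columns span $\Fil^{h_i}$ for each $i$.
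\end{definition}

Homogeneity makes the condition insensitive to unramified twists. Call $\pi$ \emph{generic at $p$} if, at each $v\mid p$, the Frobenius eigenvalues are distinct and all $n!$ refinements are non-critical and regular generic in the sense of \cite{Be}. We will see that all other $\pi$ satisfy one explicit period relation at some place.

Genericity cannot be read off from the small slope criterion \cite[Remark 2.4.6]{BCh}. For that criterion to apply to all refinements, every slope would have to be smaller than $h_2$ and larger than $h_{n-1}$, which is impossible for $n\geq3$.

\subsection{Main result}
\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Let $P$ be a period relation and $v\mid p$. There is a constant $C$ such that, for every weight $\h$,
\[
\#\{\pi\in\cA(\h):\rho_{\pi,\tilde v}\text{ satisfies }P\}\leq C\,H^{\dd-1}(\log H)^C .
\]
\end{theorem}

\begin{corollary}[Corollary \ref{cor:generic}]
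Among the $\pi\in\bigcup_{H(\h)\leq H}\cA(\h)$, the proportion that are not generic at $p$ is $O(H^{-1}(\log H)^C)$. The same bound holds in each single weight $\h$ with $\cA(\h)\neq\emptyset$ whose gaps are at least a fixed positive multiple of $H(\h)$.
\end{corollary}

\begin{corollary}[Corollary \ref{cor:etale}]
For all $\pi\in\cA(\h)$, with $O(H^{\dd-1}(\log H)^C)$ exceptions, the minimal eigenvariety is smooth, and \'etale over weight space, at every refinement of $\pi$.
\end{corollary}

Relations that involve only the eigenvalues of Frobenius can also be studied through the equidistribution of Satake parameters \cite{ST}, but that method does not see the Hodge filtration. Closer in spirit is the work of Calegari and Sardari on the relation $a_p=0$ for modular forms \cite{CS}, which also combines a local study of large weights with a finiteness property of global deformation rings. For $n\geq 3$ a relation cuts out a positive-dimensional family of local representations up to twist, and the new problem is to bound the degree of this family as the weight grows.

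\subsection{Sketch of proof}
Patching realizes $\cA(\h)$ inside the fiber $y=0$ of a finite map $y$ from a family of crystalline representations to a polydisc. It is enough to bound the degree of the hypersurface $P=0$ with respect to $y$. The equation $P=0$ is algebraic in the filtered $\varphi$-module, whereas $y$ is a transcendental function of it. We replace $y$ by a nearby algebraic function of controlled degree, and then apply B\'ezout's theorem.

To do so, we compare the $(\varphi,\Gamma)$-module with $\Dc$ on one fixed annulus. The theorem of Dwork and Robba \cite{DR} implies that the comparison matrix has size $H^{O(1)}$ on the central circle. It follows that the matrix is close to a solution of a Hermite--Pad\'e problem on $\mathbf P^1$. This problem depends only on a vector $\nu\in\Z^n$ and on three flags. One flag comes from the Hodge filtration, while $\nu$ and the other two come from a Cartan decomposition of Frobenius.

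The main local result, Theorem \ref{thm:approx}, approximates the Galois representation by rational functions. Their degree is $H(\log H)^{O(1)}$ in the $\GL_n$-orbit of the three flags, and only $(\log H)^{O(1)}$ in all other parameters. There are $O(H^{n-1})$ possible $\nu$, and triples of flags have $d-n+1$ moduli. This accounts for the expected degree $H^d$ at each place. For most $\nu$, a period relation forces the triple to lie close to a fixed divisor. One modulus is then lost, which saves a factor of $H$.

\subsection{Organization}
Section \ref{s:families} recalls what we need about families of $(\varphi,\Gamma)$-modules and defines period points. Section \ref{s:local} contains the local results. The global results are deduced in Section \ref{s:global}.

\subsection{Notations and conventions}
We normalize $\val(p)=1$ and $|x|=p^{-\val(x)}$. The cyclotomic character has Hodge--Tate weight $-1$. The coefficient field $L\subset\bar\Q_p$ is a sufficiently large finite extension of $\Q_p$, with integers $\cO$ and uniformizer $\varpi$. The norm of a matrix is the largest norm of an entry. For $\nu\in\Z^n$ we write $u^\nu=\operatorname{diag}(u^{\nu_i})$. The coordinates of $g\in\GL_n$ are the entries of $g$ and $g^{-1}$. We put $\Fl=\GL_n/B^-$ and $\cP=\GL_n\times\Fl$.

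The letter $C$ denotes a positive constant that may change at each occurrence. Constants depend only on the data declared fixed. They never depend on the weight, on the point under consideration or its field of values, or on the precision parameter $N$ introduced below.

\section{Families of $(\varphi,\Gamma)$-modules}\label{s:families}

\subsection{Rings of periods}
Let $I\subset(0,1)$ be a closed interval with rational endpoints. Let $\mathcal R_I$ be the ring of analytic functions over $\Q_p$ on the annulus $\val(T)\in I$, with Gauss norms $|\cdot|_s$ for $s\in I$. We speak of ``the annulus $I$'' and ``the circle $s$''. As usual $\varphi(T)=(1+T)^p-1$ and $t=\log(1+T)$. The zeros $\zeta-1$ of $t$, with $\zeta$ of exact order $p^m$, lie on the circle $1/(p^{m-1}(p-1))$.

Let $\B_I\supset\mathcal R_I$ be the corresponding Fargues--Fontaine ring of $\mathbf C_p^\flat$. The Gauss norms extend to multiplicative norms on $\B_I$. They are preserved by $G_{\Q_p}$, and $|\varphi f|_{s/p}=|f|_s$. We write $\B_s=\B_{[s,s]}$. The structure sheaf of the Fargues--Fontaine curve has $H^0=\Q_p$ and $H^1=0$. Equivalently, the sequence
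\begin{equation}\label{eq:FF}
0\to\Q_p\to\B_{[s/p,s]}\xrightarrow{1-\varphi}\B_{s/p}\to0
\end{equation}
is exact \cite[Chapter 8]{FF}, \cite[\S II.2]{FS}.

For a complete extension $K$ of $\Q_p$, we give $K\hot\B_I$ the tensor product norm and extend $\varphi$ and the Galois action $K$-linearly. The sequence \eqref{eq:FF} splits as a sequence of Banach spaces. So for fixed $s$, every $M\in K\hot\B_{[s/p,s]}$ lies within $C|M-\varphi M|_{s/p}$ of an element of $K$.

\subsection{A fixed annulus}\label{ss:annulus}
Fix a complete local noetherian $\cO$-algebra $R$ with residue field $\cO/\varpi$, and a continuous representation $\rho:G_{\Q_p}\to\GL_n(R)$. Fix generators $z_i$ of its maximal ideal, and fix $r<r'<1$ in $p^{\Q}$. Let $\Sp\mathcal S$ be the affinoid $\{|z_i|\leq r'\}$ in the generic fiber of $R$.

By \cite[Th\'eor\`eme 4.2.9]{BC} (see also \cite[\S2.2]{Bel}), $\rho$ has a finite projective $(\varphi,\Gamma)$-module $D$ with coefficients in $\mathcal S$ on some annulus $(0,s^*]$, with $s^*<1$. Its formation commutes with base change. After extending scalars to $\mathcal S\hot\B_I$, for $I\subset(0,s^*]$, it is identified with the representation $\rho$, compatibly with $\varphi$ and $G_{\Q_p}$. The derivative of the $\Gamma$-action is a connection $\nabla$ over the derivation $t(1+T)\,d/dT$.

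Fix $m$ so large that $s_0=1/(p^{m-1}(p-1))$ satisfies $ps_0\leq s^*$. From now on,
\begin{gather*}
\kappa=(p-1)s_0,\qquad s_1=s_0+\tfrac\kappa2,\\
I=[s_0/p,\,ps_0]=[s_0-\tfrac\kappa p,\,s_0+\kappa],\qquad J=[s_1/p,\,s_1]=[s_0-\tfrac\kappa{2p},\,s_0+\tfrac\kappa2].
\end{gather*}
For an integer $N\geq2$ we put $\eps=p^{-\kappa N}$.

Let $k$ be a complete algebraically closed field containing $(\B_{s_0},|\cdot|_{s_0})$ isometrically, and embed $\bar\Q_p$ in $k$. The letter $K$ will denote a complete extension of $k$. The inclusion of $\B_{s_0}$ in $k$ extends to a contractive $K$-algebra map
\[
\theta:K\hot\B_{s_0}\to K .
\]
Put $T_0=\theta(T)$ and $u=T/T_0$. The circle $s_0$ is $|u|=1$. The disc $|u-1|<1$ is a generic disc in Dwork's sense: it contains no zero of $t$, and $|t|=|t|_{s_0}$ on it.

A \emph{point} is a continuous $L$-algebra map $x:\mathcal S\to K$ with $|x(z_i)|\leq r$ for all $i$. Given a basis $e$ of $D_x$ on the annulus $I$, define matrices by
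\[
\varphi(e)=e\Phi,\qquad \nabla e=e\mathcal N,\qquad (\text{standard basis of }\rho_x)=e\Omega .
\]
Here $\Phi$ is defined on $[s_0/p,s_0]$, we have $\Omega\in\GL_n(K\hot\B_I)$, and $\Phi\varphi(\Omega)=\Omega$.

\begin{lemma}\label{lem:basis}
One can choose $e$ at every point so that the following hold.
\begin{enumerate}
\item[(a)] The matrices $\Phi^{\pm1}$, $\mathcal N$ and $\Omega^{\pm1}$ have norm at most $C$.
\item[(b)] For each $N$ there is a $\Q_p$-subspace $E\subset\B_J$ of dimension at most $N^C$, independent of $x$, such that $\Omega$ is within $\eps$ of $M_n(K\otimes E)$ in $M_n(K\hot\B_J)$.
\end{enumerate}
\end{lemma}
\begin{proof}
On the annulus $I$, the fiber of $D$ at a Berkovich point of $\mathcal S$ is free, because the ring of a closed annulus over a field is principal. Approximating a basis of the fiber gives a basis over an affinoid neighborhood. Finitely many such neighborhoods cover $\Sp\mathcal S$. We specialize one of these finitely many bases, which proves (a).

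Choose generators $e_l'$ of $D$ over $\mathcal S\hot\mathcal R_I$. Write the standard basis as $\sum e'_l\omega_l$, with row vectors $\omega_l$ over $\mathcal S\hot\B_I$, and write $e_l'=ec_l$. Then $\Omega=\sum c_l\omega_l$.

At $x$, the $c_l$ are uniformly bounded on $I$, and $J$ lies in the interior of $I$. So on $J$ their Laurent terms of degree outside $[-CN,CN]$ are negligible to the required precision. Each $\omega_l$ is represented by a power series in the $z_i$ which converges for $|z_i|\leq r'$. At $x$, its terms of degree greater than $CN$ are negligible too. Take $E$ to be spanned by the products of the $T^j$, $|j|\leq CN$, with the components in $\B_I$ of the remaining coefficients.
\end{proof}

\subsection{Period points}
In the local sections, $\h=(h_1<\dots<h_n)$ is a single tuple, and $H\geq3$ is an integer with $|h_i|\leq H$. A point $x$ is \emph{crystalline of weight $\h$} if it factors through a reduced $L$-affinoid $\mathcal S$-algebra $\mathcal S'$ whose closed points are all crystalline of weight $\h$.

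\begin{proposition}\label{prop:cris}
For such $x$ there is an $n$-dimensional filtered $\varphi$-module $\Dc(x)$ over $K$, with jumps $h_i$ and $\val(\det\varphi)=\sum h_i$, and a $(\varphi,\Gamma)$-equivariant isomorphism
\[
D_x[1/t]\simeq(K\hot\mathcal R_I)[1/t]\otimes_K\Dc(x)
\]
on the annulus $I$. Near $\zeta-1$, with $\zeta$ of order $p^{j}$, it identifies $D_x$ with the lattice spanned by the $t^{-h_i}\varphi^{j}(\Fil^{h_i})$.
\end{proposition}
\begin{proof}
At closed points, and on a small enough annulus $(0,s]$, this is Berger's description of the $(\varphi,\Gamma)$-module of a crystalline representation \cite{Ber1,Ber2}, together with weak admissibility. Over $\mathcal S'$, the module $\Dc$ is projective of rank $n$, commutes with base change, and equals $D[1/t]^\Gamma$ on a small enough annulus \cite[Th\'eor\`eme C]{BC}, \cite[\S1.1]{Bel}.

On each closed fiber, the determinant of the comparison map is $t^{\sum h_i}$ times a unit. Since $\mathcal S'$ is reduced, the same holds over $\mathcal S'$. The completed stalks at the zeros of $t$ are $\Gamma$-stable projective lattices, so they are graded by the eigenvalues of $\nabla=t\,d/dt$. They therefore come from filtrations of $\Dc$ by direct summands. On closed fibers these filtrations are the $\varphi^j(\Fil^\bullet)$, so they have this form over $\mathcal S'$.

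Finally, the annulus need not depend on $\h$. Indeed $\varphi$ is bijective on $\Dc$, so applying the usual left inverse of $\varphi$ extends the elements of $\Dc$ from $(0,s/p]$ to $(0,s]$ whenever $s\leq s^*$. The other assertions descend along $\varphi$. Now specialize at $x$.
\end{proof}

Over $(K\hot\B_I)[1/t]$ we have identified $\Dc(x)$ with $\rho_x$. Applying $\theta$ gives an isomorphism $\Dc(x)\simeq K^n$, and so a basis $b$ of $\Dc(x)$.

\begin{definition}
The \emph{period point} of $x$ is $\mathrm{per}(x)=(A,\mathcal F)\in\cP(K)$, where $A$ is the matrix of $\varphi$ and $\mathcal F$ is the flag $\varphi^m(\Fil^\bullet)$, both in the basis $b$.
\end{definition}

This pair is conjugate under $A^m$ to $(A,\Fil^\bullet)$, so the two satisfy the same period relations. Define the comparison matrix $X$ by $e=bX$. Then $t^HX^{\pm1}$ is analytic on $I$, and
\begin{equation}\label{eq:X}
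A\varphi(X)=X\Phi,\qquad \nabla X=X\mathcal N,\qquad \theta(g(X\Omega))=\rho_x(g)\quad(g\in G_{\Q_p}).
\end{equation}
The last identity holds because $g(X\Omega)=X\Omega\rho_x(g)$ and $\theta(X\Omega)=1$. In particular, $\theta(gX)^{\pm1}$ has norm at most $C$.

\section{Rational approximation of crystalline representations}\label{s:local}
We keep the data of Section \ref{ss:annulus} fixed, and $x$ denotes a crystalline point of weight $\h$.

\subsection{The size of the comparison matrix}
We use the theorem of Dwork and Robba in the following form \cite{DR}, \cite[Chapter IV, \S3]{DGS}. Let $Y$ be an $n\times n$ matrix, analytic and invertible on the disc $|z|<1$. If $(dY/dz)Y^{-1}$ is bounded by $c\geq1$, then $\frac1{j!}(d^jY/dz^j)Y^{-1}$ is bounded by $(cj)^{n-1}$ for all $j\geq1$.

\begin{proposition}\label{prop:size}
We have $|X^{\pm1}|_{s_0}\leq H^C$ and $|A^{\pm1}|\leq p^{CH}$.
\end{proposition}
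\begin{proof}
Put $z=u-1$. By \eqref{eq:X}, $X^{-1}dX/dz$ is bounded by $C$ on the generic disc, and $X^{\pm1}$ is bounded by $C$ at $z=0$. Apply the Dwork--Robba theorem to ${}^tX$ and to $X^{-1}$. We find that the coefficient of $z^j$ in $X^{\pm1}$ has norm at most $C(j+1)^{n-1}$.

Let $H'=H+\log^+|A|+\log^+|A^{-1}|$. The first identity in \eqref{eq:X} gives
\[
|X|_{s_0/p}\leq C|A|\,|X|_{s_0},\qquad |X|_{ps_0}\leq C|A^{-1}|\,|X|_{s_0}.
\]
Let $f=\sum f_ju^j$ be an entry of $t^HX$ of maximal norm on the circle $s_0$. Then $|f|_s\leq p^{CH'}|f|_{s_0}$ at both endpoints $s$ of $I$. Hence $|f_j|=|f|_{s_0}$ only if $|j|\leq CH'$. After scaling, the reduction of $f$ is thus a non-zero Laurent polynomial whose order of vanishing $j_0$ at $u=1$ is at most $CH'$.

The coefficient of $z^{j_0}$ in $f$ has norm $|f|_{s_0}$. The Taylor coefficients of $t^H$ have norm at most $|t|_{s_0}^H$, so the first paragraph gives $|X|_{s_0}\leq C(j_0+1)^{n-1}$. The same argument applies to $X^{-1}$. Thus
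\begin{equation}\label{eq:prelim}
|X^{\pm1}|_{s_0}\leq (H')^C .
\end{equation}

It remains to show that $H'=O(H)$. Let $\mu\in K^n$ be a row vector. By \eqref{eq:X} and \eqref{eq:prelim}, the norms of $\mu X$ on the circles $s_0/p$, $s_0$ and $ps_0$ are $|\mu A|$, $|\mu|$ and $|\mu A^{-1}|$, up to factors $(H')^{\pm C}$. The function $s\mapsto\log|t^H\mu X|_s$ is convex, and $(p+1)s_0=ps_0+p\cdot(s_0/p)$. Therefore
\[
(p+1)\log|\mu|\leq\log|\mu A^{-1}|+p\log|\mu A|+C(H+\log H').
\]
Choose $\mu$ with $|\mu|=1$ and $|\mu A|=|A^{-1}|^{-1}$. We obtain $(p-1)\log|A^{-1}|\leq C(H+\log H')$. Using $X^{-1}\mu$, for column vectors $\mu$, exchanges the roles of $A$ and $A^{-1}$. So $H'\leq C(H+\log H')$, as required.
\end{proof}

By the Cartan and Iwasawa decompositions we can write
\begin{equation}\label{eq:cartan}
A=a_1\tau a_2^{-1},\qquad \mathcal F=a_3B^-,\qquad a_1,a_2,a_3\in\GL_n(\cO_K),
\end{equation}
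with $\tau$ diagonal and $\val(\tau_1)\leq\dots\leq\val(\tau_n)$. Define $\nu=\nu(A)\in\Z^n$ by $\nu_i=\lfloor\val(\tau_i)/\kappa\rfloor$. It depends only on $A$. Propositions \ref{prop:cris} and \ref{prop:size} show that
\begin{equation}\label{eq:nu}
\nu_1\leq\dots\leq\nu_n,\qquad |\nu_i|\leq CH,\qquad \Bigl|\sum\nu_i-\kappa^{-1}\sum h_i\Bigr|\leq n .
\end{equation}
For given $\h$, there are $O(H^{n-1})$ such $\nu$. Put
\[
V_0=u^\nu a_2^{-1}X,\qquad V_\infty=u^{p\nu}a_1^{-1}X,\qquad \Delta=\tau\,(u^p/\varphi(u))^\nu .
\]
Then \eqref{eq:X} gives
\begin{equation}\label{eq:V}
V_\infty\Phi=\Delta\varphi(V_0),\qquad\text{and hence}\qquad V_\infty\Omega=\Delta\varphi(V_0\Omega).
\end{equation}

\begin{lemma}\label{lem:V}
We have $|V_0^{\pm1}|_s\leq H^C$ for $s\in[s_0,ps_0]$. For $s\in[s_0/p,s_0]$ we have $|V_\infty^{\pm1}|_s\leq H^C$ and $|\Delta^{\pm1}|_s\leq C$.
\end{lemma}
\begin{proof}
The function $u^p/\varphi(u)$ has constant valuation $-\kappa$, which bounds $\Delta^{\pm1}$. Proposition \ref{prop:size} bounds $V_0^{\pm1}$ and $V_\infty^{\pm1}$ on the circle $s_0$. Then \eqref{eq:V} bounds $V_0^{\pm1}$ on the circle $ps_0$ and $V_\infty^{\pm1}$ on the circle $s_0/p$. There are no poles between these circles, so we conclude by convexity.
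\end{proof}

We write $[f]_{<j}$, and so on, for truncations of Laurent series in $u$. We expand $V_0^{\pm1}$ on the open annulus $(s_0,ps_0)$ and $V_\infty^{\pm1}$ on $(s_0/p,s_0)$. On these annuli the lemma gives
\begin{equation}\label{eq:tails}
\bigl|[V_0^{\pm1}]_{<-N}\bigr|_s\leq H^C\eps\,p^{N(s-s_0)},\qquad \bigl|[V_\infty^{\pm1}]_{>pN}\bigr|_s\leq H^C\eps\,p^{pN(s_0-s)} .
\end{equation}

\subsection{A Pad\'e problem for three flags}
Fix $\h$, $\nu$ and $N$. For $\sigma=(\sigma_1,\sigma_2,\sigma_3)\in\GL_n(K)^3$, let $\cK(\sigma)$ be the space of $f\in K(u)^n$ such that
\begin{itemize}
\item $u^{-pN}u^{p\nu}\sigma_1^{-1}f$ is regular at $u=\infty$;
\item $u^{N}u^\nu\sigma_2^{-1}f$ is regular at $u=0$;
\item $(1+T-\zeta)^{\h}\sigma_3^{-1}f$ is regular at $T=\zeta-1$, for each $\zeta$ of order $p^m$;
\item $f$ is regular everywhere else.
\end{itemize}
Let $\mathsf B=B^+\times B^-\times B^-$. Since $\nu$ and $\h$ are increasing, $\cK(\gamma\sigma b)=\gamma\cK(\sigma)$ for $\gamma\in\GL_n(K)$ and $b\in\mathsf B(K)$.

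\begin{definition}
An \emph{$N$-chart} at $(A,\mathcal F)\in\cP(K)$ is a tuple $c=(a_1',a_2',\tau,\gamma,\sigma)$ for which there is a decomposition \eqref{eq:cartan}, with this $\tau$, such that
\[
|a_1'-a_1|\leq\eps,\qquad |a_2'-a_2|\leq\eps,\qquad (a_1',a_2',a_3)\in\gamma\sigma\mathsf B(K).
\]
We view $c$ as a point of the variety $\mathcal Q=\GL_n^4\times\GL_n^3$. Its \emph{type} is $(\nu(A),\dim\cK(\sigma))$.
\end{definition}

\begin{lemma}\label{lem:pade}
Suppose that $N\geq C\log H$, with $C$ large enough, and let $c$ be an $N$-chart at $\mathrm{per}(x)$. Then $\cK=\gamma\cK(\sigma)$ has dimension at most $CN$. Moreover, there is an $X'\in\GL_n(K(u))$ with columns in $\cK$ such that:
\begin{enumerate}
\item[(a)] $(X')^{-1}f$ is analytic on $J$ for every $f\in\cK$;
\item[(b)] $V_0'=u^\nu(a_2')^{-1}X'$ and $V_\infty'=u^{p\nu}(a_1')^{-1}X'$ satisfy
\[
|V_0'-V_0|_{s_1}\leq H^C\eps^{1/2},\qquad |V'_\infty-V_\infty|_{s_1/p}\leq H^C\eps^{1/2};
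\]
\item[(c)] $|\theta(g(X'\Omega))-\rho_x(g)|\leq H^C\eps$ for all $g\in G_{\Q_p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $s_\pm=s_0\pm\kappa/(2p(H+N))$. On the circles $s_\pm$, the powers $u^j$ with $j=O(H+N)$ are bounded. Consider $W_0=u^\nu(a_2')^{-1}X$ on the circle $s_+$, and $W_\infty=u^{p\nu}(a_1')^{-1}X$ on the circle $s_-$. On these circles, $W_0^{\pm1}$ and $W_\infty^{\pm1}$ are within $H^C\eps$ of $V_0^{\pm1}$ and $V_\infty^{\pm1}$. So by \eqref{eq:tails}, the tails $[W_0^{\pm1}]_{<-N}$ and $[W_\infty^{\pm1}]_{>pN}$ have norm at most $H^C\eps$.

For a vector $f$ of analytic functions on $[s_-,s_+]$, put
\[
\Psi(f)=\bigl([W_0f]_{<-N},\,[W_\infty f]_{>pN}\bigr).
\]
The target is the Banach space of pairs $\eta=(\eta_-,\eta_+)$ of series in the indicated degrees which converge on the circles $s_+$ and $s_-$ respectively.

Multiplication by $X$ identifies $\ker\Psi$ with $\cK=\cK(a_1',a_2',a_3)$. Indeed, by Proposition \ref{prop:cris}, the vectors $Xf$ are exactly the meromorphic vectors on $[s_-,s_+]$ that satisfy the last two conditions defining $\cK$. The equation $\Psi(f)=0$ says that $Xf$ extends over the two complementary discs and satisfies the first two conditions. A meromorphic function on $\mathbf P^1$ is rational.

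If $f\in\ker\Psi$, then writing $f=W_0^{-1}(W_0f)$ shows that $|[f]_{<-2N}|\leq H^C\eps|f|$. In the same way $|[f]_{>2pN}|\leq H^C\eps|f|$. So $f$ is determined by its coefficients in degrees $[-2N,2pN]$, which bounds the dimension.

Next define
\[
\Theta(\eta)=[W_0^{-1}\eta_-]_{<0}+[W_\infty^{-1}\eta_+]_{>0}.
\]
This is analytic on $[s_-,s_+]$, of norm at most $H^C|\eta|$. On the circle $s_+$, it differs from $W_0^{-1}\eta_-$ by a power series of norm at most $H^C|\eta|$. Hence $[W_0\Theta(\eta)]_{<-N}=\eta_-+O(H^C\eps|\eta|)$. The same holds at infinity, so $\Psi\Theta=1+O(H^C\eps)$. Thus $\Psi$ has a right inverse of norm at most $H^C$.

The columns of the identity matrix have images of norm at most $H^C\eps$ under $\Psi$. Correcting them, we obtain a matrix $Y=1+O(H^C\eps)$ on $[s_-,s_+]$ with columns in $\ker\Psi$. Put $X'=XY$. Then (c) follows from \eqref{eq:X}.

The series $V_0'-[V_0]_{\geq-N}$ has no terms of degree less than $-N$, and its norm on the circle $s_+$ is at most $H^C\eps$. Its norm on $[s_+,s_1]$ is therefore at most $H^C\eps p^{N\kappa/2}=H^C\eps^{1/2}$. By \eqref{eq:tails}, the same bound holds for $V_0'-V_0$. In the same way, it holds for $V'_\infty-V_\infty$ on $[s_1/p,s_-]$. This proves (b). It also shows that $X'$ is invertible on these two annuli. On $[s_-,s_+]$ we have $(X')^{-1}f=Y^{-1}X^{-1}f$, so (a) follows.
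\end{proof}

\subsection{Recovering the Galois action}
\begin{theorem}\label{thm:approx}
There is a constant $C$ with the following property. Let $N\geq C\log H$. Suppose given finitely many crystalline points $x$ of weight $\h$, and $N$-charts $c_x$ at their period points, all of the same type. Then there are a polynomial $Q$ and matrices of polynomials $Q_g$, for $g\in G_{\Q_p}$, on $\mathcal Q$ over $k$, such that:
\begin{enumerate}
\item[(a)] they have degree at most $HN^C$ in $\sigma$, and at most $N^C$ in the other coordinates;
\item[(b)] $Q(c_x)\neq0$ and $|\rho_x(g)-Q_g(c_x)/Q(c_x)|\leq\eps^{1/4}$ for all the given $x$ and all $g$.
\end{enumerate}
\end{theorem}
\begin{proof}
We first work at one point $x$. Let $E$ be as in Lemma \ref{lem:basis}. For a square matrix $\Pi$ with columns in $\cK\otimes_{\Q_p}E$, define matrices over $K\hot\B_{s_1}$ and $K\hot\B_{s_1/p}$ by
\[
\alpha(\Pi)=u^\nu(a_2')^{-1}\Pi,\qquad \beta(\Pi)=u^{p\nu}(a_1')^{-1}\Pi-\Delta\varphi(\alpha(\Pi)).
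\]
Fix isomorphisms of $\B_{s_1}$ and $\B_{s_1/p}$ with the Banach space $c_0(\Q_p)$ of null sequences. Using the resulting equivalent norms, consider the inequalities
\begin{equation}\label{eq:ineq}
|\alpha(\Pi)|\leq H^{C_1},\qquad |\beta(\Pi)|\leq H^{C_1}\eps^{1/2},\qquad |\theta(\Pi)-1|\leq H^{C_1}\eps^{1/2}.
\end{equation}
They have a solution if the constant $C_1$ is large enough. Indeed, take $\Pi=X'\Omega'$, with $\Omega'\in M_n(K\otimes E)$ within $\eps$ of $\Omega$, and use \eqref{eq:V} and Lemma \ref{lem:pade}. Increasing $C_1$ by at most $1$, we assume that $H^{C_1}\in p^{\Q}$.

We claim that \emph{every} solution of \eqref{eq:ineq} satisfies
\begin{equation}\label{eq:sound}
|\theta(g\Pi)-\rho_x(g)|\leq H^C\eps^{1/2}\leq\eps^{1/4}.
\end{equation}
By Lemma \ref{lem:pade}(a), $\Pi=X'\Omega M$ for some $M\in M_n(K\hot\B_J)$. Since $\alpha(\Pi)=V_0'\Omega M$, we have $|M|_{s_1}\leq H^C$. Then \eqref{eq:V} and Lemma \ref{lem:pade}(b) give
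\[
\beta(\Pi)=V'_\infty\Omega\,(M-\varphi M)+O(H^C\eps^{1/2}).
\]
So $|M-\varphi M|_{s_1/p}\leq H^C\eps^{1/2}$. By \eqref{eq:FF}, $M$ is within $H^C\eps^{1/2}$ of a matrix over $K$. The last inequality in \eqref{eq:ineq} and Lemma \ref{lem:pade}(c) show that this matrix may be taken to be $1$. Applying Lemma \ref{lem:pade}(c) again proves the claim.

It remains to produce a solution by one rational formula. Let $\mathcal L\subset k(u)$ be the space of functions with poles of order at most $C(H+N)$ at $0$, $\infty$ and the $\zeta-1$ with $\zeta$ of order $p^m$, and with no other poles. By \eqref{eq:nu}, $\cK(\sigma)\subset K\otimes_k\mathcal L^n$. Write $\Pi=\gamma\Xi$, and take as unknowns the coordinates of
\[
\Xi\in M_n(K\otimes_k\mathcal L\otimes_{\Q_p}E).
\]
Their number $r_1$ is at most $HN^C$. The condition that the columns of $\Xi$ lie in $\cK(\sigma)\otimes E$ is a homogeneous linear system whose coefficients are $k$-linear in the coordinates of $\sigma$. At $c_x$ its solution space $\mathcal U_x$ has dimension $r_2=n\dim\cK\dim E\leq N^C$, which is independent of $x$. Choose $r_1-r_2$ general $k$-linear combinations of the equations. They still define $\mathcal U_x$ for each of the finitely many $x$.

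Choose $\lambda_0,\lambda_1,\lambda_2\in k^\times$ with $|\lambda_1|=H^{-C_1}$ and $|\lambda_2|=H^{-C_1}\eps^{-1/2}$. Consider the injective affine map
\[
\Lambda:\mathcal U_x\to c_0(K),\qquad \Lambda(\Xi)=\bigl(\lambda_0\Xi,\ \lambda_1\alpha(\Pi),\ \lambda_2\beta(\Pi),\ \lambda_2(\theta(\Pi)-1)\bigr).
\]
If $\lambda_0$ is small enough, then for each $x$ there is a $\Xi_0\in\mathcal U_x$ with $|\Lambda(\Xi_0)|\leq1$.

The image of the linear part of $\Lambda$ has an orthonormal basis, by Gaussian elimination. Let $\ell:c_0(K)\to K^{r_2}$ be given by a matrix over $\cO_k$ with finitely many non-zero entries. If its reduction is general, then $\ell$ is an isometry on that image. The residue field of $k$ is infinite, so one $\ell$ works for all our $x$. The equation $\ell\Lambda(\Xi)=0$ then has a unique solution $\Xi_1\in\mathcal U_x$, and
\[
|\Lambda(\Xi_1)-\Lambda(\Xi_0)|=|\ell\Lambda(\Xi_0)|\leq1 .
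\]
Hence $\gamma\Xi_1$ satisfies \eqref{eq:ineq}.

We have constructed a square linear system which is non-singular at every $c_x$. Of its equations, $r_1-r_2$ involve only $\sigma$, and do so linearly. The other $r_2$ have coefficients that are polynomials over $k$ of degree at most $3$ in $(a_1',a_2',\tau,\gamma)$. The matrix $\theta(g(\gamma\Xi))$ is $k$-bilinear in $\gamma$ and $\Xi$. Cramer's rule and \eqref{eq:sound} finish the proof.
\end{proof}

\begin{corollary}\label{cor:inj}
Let $\eta$ be the point of the Berkovich space $\cP_k^{\mathrm{an}}$ defined by $\mathrm{per}(x)$. Then $\rho_x$ takes values in $\GL_n(\cH(\eta))$, where $\cH(\eta)\subset K$ is the completed residue field. For fixed $\h$, it depends only on $\eta$.
\end{corollary}
\begin{proof}
Choose \eqref{eq:cartan} over $\cH(\eta)$. Then $(a_1,a_2,\tau,1,(a_1,a_2,a_3))$ is an $N$-chart for every $N$. Apply the theorem to one or two points above $\eta$, and let $N\to\infty$.
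\end{proof}

\subsection{Period relations and triples of flags}
We now use the freedom in the choice of a chart to put $\sigma$ on a variety of small dimension.

\begin{lemma}\label{lem:slice}
Let $\mathcal Y\subset\GL_n^3$ be the whole space, or a hypersurface stable under $\GL_n\times\mathsf B$. There is a subvariety $\Sigma\subset\mathcal Y$, of dimension at most $d-n+1$ or $d-n$ respectively, such that $\GL_n\Sigma\,\mathsf B$ is Zariski dense in $\mathcal Y$.
\end{lemma}
\begin{proof}
We may assume that $\mathcal Y$ is irreducible. Let $\bar{\mathcal Y}$ be its image in $\GL_n^3/\mathsf B\simeq\Fl^3$. Note that $3d-(n^2-1)=d-n+1$. So it suffices to find a point of $\bar{\mathcal Y}$ with finite stabilizer in $\mathrm{PGL}_n$. We can then take for $\Sigma$ a lift of a slice transverse to a general orbit.

One of the projections $\bar{\mathcal Y}\to\Fl^2$ is dominant. Indeed, if the projection to the first two factors is not, then $\bar{\mathcal Y}$ is the product of an invariant divisor with the third factor, and it surjects onto the last two factors.

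The fiber of a dominant projection over a pair of opposite flags has codimension at most one in $\Fl$. The stabilizer of the pair is a maximal torus. The flags fixed by a non-central cocharacter of this torus lie in finitely many flag varieties of proper Levi subgroups. These have codimension at least $n-1\geq2$, so they do not cover the fiber.
\end{proof}

\begin{proposition}\label{prop:charts}
Fix $\cZ\subset\cP_k$, equal either to $\cP_k$ or to the zero locus of a period relation $P$. Put $\iota=0$ in the first case and $\iota=1$ in the second. For each $N$ and $\nu$ there are a constructible set $W_\nu\subset\cZ\times\mathcal Q$ over $k$ and an integer $d(\nu)\geq0$ such that:
\begin{enumerate}
\item[(a)] $W_\nu$ has finite fibers over $\cZ$, and is defined by at most $C$ equations and inequations of degree at most $C$;
\item[(b)] if $K$ is algebraically closed, every $(A,\mathcal F)\in\cZ(K)$ with $\nu(A)=\nu$ has an $N$-chart in $W_\nu(K)$;
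\item[(c)] the image of $W_\nu$ under the projection $\sigma$ has dimension at most $d(\nu)$;
\item[(d)] for each $\h$, the sum of $H^{d(\nu)}$ over the $\nu$ satisfying \eqref{eq:nu} is at most $CNH^{d-\iota}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal Y$ and $\Sigma$ be as in Lemma \ref{lem:slice}. Suppose that a triple $a=(a_1,a_2,a_3)$ as in \eqref{eq:cartan} is within $\eps$ of $\mathcal Y(K)$. Then there is an $N$-chart with $\sigma\in\Sigma$. Indeed, a Zariski dense open subset of $\mathcal Y$ is dense in $\mathcal Y(K)$ for the valuation topology. So some $a''\in\GL_n\Sigma\,\mathsf B$ is within $\eps$ of $a$, and we take $a_i'=a_3(a_3'')^{-1}a_i''$.

We can always take $\mathcal Y=\GL_n^3$ and $d(\nu)=d-n+1$. If $\iota=0$ we do so, and (d) follows. If $\iota=1$, expand
\[
P(a_1\tau a_2^{-1},a_3)=\sum_{\chi}\chi(\tau)P_\chi(a)
\]
as a finite sum over characters $\chi\in\Z^n$ of the diagonal torus, with $P_\chi\neq0$. Call $\nu$ \emph{good} if it is strictly increasing and $|\langle\chi-\chi',\nu\rangle|\geq C_2N$ for all distinct $\chi,\chi'$ in the sum. Here $C_2$ is a large constant.

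Let $\nu$ be good, and let $\chi_0$ minimize $\langle\chi,\nu\rangle$. Then
\[
P_{\chi_0}(a)=\lim_{z\to0}z^{-\langle\chi_0,\nu\rangle}P(a_1z^\nu a_2^{-1},a_3).
\]
For unipotent $b_1\in B^+$ and $b_2\in B^-$, both $z^{-\nu}b_1z^\nu$ and $z^\nu b_2z^{-\nu}$ tend to $1$. So $P_{\chi_0}$ is unchanged when $a_i$ is replaced by $a_ib_i$. It transforms by characters under right multiplication of $a_1$ and $a_2$ by diagonal matrices, under right multiplication of $a_3$ by $B^-$, and under $\GL_n$. Its zero locus $\mathcal Y$ is therefore stable under $\GL_n\times\mathsf B$.

At a point of $\cZ(K)$ with $\nu(A)=\nu$, the expansion gives $|P_{\chi_0}(a)|\leq C\eps^{C_2}$. Now let $f$ be any polynomial of Gauss norm $1$, and let $a$ be an integral point with $|f(a)|<1$. Then $f$ has a zero within $|f(a)|^{1/\deg f}$ of $a$: restrict $f$ to a general line through $a$ and use the Newton polygon. Apply this to the numerator of $P_{\chi_0}$. If $C_2$ is large enough, $a$ is within $\eps$ of $\mathcal Y(K)$.

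For good $\nu$ we use this $\mathcal Y$, and put $d(\nu)=d-n$. For the other $\nu$ we use $\GL_n^3$. Since $P$ is homogeneous in $A$, the differences $\chi-\chi'$ have coordinate sum zero, and so they are not proportional to $(1,\dots,1)$. Thus only $O(NH^{n-2})$ of the $\nu$ in \eqref{eq:nu} fail to be good. The sum in (d) is then
\[
O(H^{n-1}H^{d-n}+NH^{n-2}H^{d-n+1})=O(NH^{d-1}).
\]

Only finitely many $\Sigma$ have been used, independently of $N$ and $\nu$. It remains to choose the charts algebraically, for each fixed $\Sigma$. Replace $\eps$ by $|\delta|$ in the definition of a chart, where $\delta$ is a new variable. The condition ``$c$ is a chart at $(A,\mathcal F)$ and $\sigma\in\Sigma$'' is then a first-order formula in the language of valued fields, with parameters in $k$.

The theory of algebraically closed non-trivially valued fields is model complete \cite{Ro}. So in any such field containing $k$, if a solution $c$ exists, then one exists that is algebraic over $k(A,\mathcal F,\delta)$. This solution lies on a constructible subset of $\cZ\times\mathbf A^1\times\mathcal Q$, defined over $k$, with finite fibers over $\cZ\times\mathbf A^1$. By the compactness theorem, a finite union $W$ of such subsets contains a solution whenever one exists. Let $W_\nu$ be the fiber of $W$ at an element $\delta\in k$ with $|\delta|=\eps$. This gives (a), (b) and (c).
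\end{proof}

\section{Application to eigenvarieties}\label{s:global}
We return to the setting of Section \ref{ss:setting}.

\subsection{Patched modules}
We use the patching construction of \cite{CEGGPS}, in the form given in \cite[\S3]{BHS1} and \cite[\S3.2]{BHS2}. It provides the following objects.
\begin{enumerate}
\item[(P1)] A ring $R_\infty=(\hot_{v\mid p}R_v)\hot R'$. Here $R_v$ is a quotient of the framed deformation ring of $\bar\rho_{\tilde v}$, and $R'$ is a flat complete local noetherian $\cO$-algebra. Write $\dim R'=1+b$.
\item[(P2)] A local map $S_\infty=\cO[[y_1,\dots,y_q]]\to R_\infty$, where $q=b+[F^+:\Q](n^2+d)$.
\item[(P3)] A module $M_\infty$ with commuting actions of $R_\infty$ and $K_p$, which is finite projective over $S_\infty[[K_p]]$.
\end{enumerate}
Let $V_\h$ be a $K_p$-stable lattice in the algebraic representation corresponding to $\h$. Then $M_\h=M_\infty\otimes_{\cO[[K_p]]}V_\h$ is finite free over $S_\infty$, and it has two further properties.
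\begin{enumerate}
\item[(P4)] The module $M_\h/(y)$ is dual to the space of automorphic forms of weight $\h$ and level $U^pK_p$, localized at $\bar\rho$. The ring $R_\infty$ acts on it through a surjection onto the spherical Hecke algebra.
\item[(P5)] The closed points in the support of $M_\h[1/p]$ are crystalline at each $v\mid p$, with weights $(h_{i,v})_i$ (see \cite[\S4]{CEGGPS}).
\end{enumerate}

Since $\bar\rho$ is absolutely irreducible, each $\pi\in\cA(\h)$ has cuspidal base change. By \cite[Th\'eor\`emes 5.4 and 5.9]{La}, it occurs with multiplicity one and is determined by its Hecke eigenvalues. Thus $\cA(\h)$ injects into the set of $\bar\Q_p$-points of the support of $M_\h/(y)$.

Let $\bar K=\prod_{v\mid p}\GL_n(\mathbf F_p)$, and let $\bar M$ be the module of coinvariants of $M_\infty/(\varpi,y)$ under the kernel of $K_p\to\bar K$. It is a finite projective $(\cO/\varpi)[\bar K]$-module. We take $V_\h$ to be an algebraic lattice, so that
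\begin{equation}\label{eq:Mbar}
M_\h/(\varpi,y)=\bar M\otimes_{\bar K}V_\h/\varpi .
\end{equation}

\begin{proposition}\label{prop:lower}
There is a non-empty set of congruence classes of weights modulo $p-1$ such that $\cA(\h)$ is empty outside these classes, while inside them
\[
\#\cA(\h)\geq C^{-1}\prod_{v\mid p}\prod_{i<j}(h_{j,v}-h_{i,v})-CH^{\dd-1}.
\]
\end{proposition}
\begin{proof}
The dimensions of the spaces $\pi_f^{U^pK_p}$ are bounded, by Bernstein's uniform admissibility theorem \cite{Bn}. So it suffices to estimate the dimension of \eqref{eq:Mbar}. It is zero unless the central character of $V_\h/\varpi$ matches one occurring in $\bar M$. This is a congruence condition modulo $p-1$, and it holds for some $\h$ because $\bar\rho$ occurs in our level.

Assume that the condition holds. As $\bar M$ is projective, the dimension is an inner product of Brauer characters. The central elements of $\bar K$ contribute at least $C^{-1}\operatorname{rank}V_\h$. By Weyl's character formula, each non-central semisimple element contributes $O(H^{\dd-1})$. Weyl's dimension formula finishes the proof.
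\end{proof}

\subsection{Upper bounds via B\'ezout's theorem}
\begin{theorem}\label{thm:main}
Fix a period relation $P$ and a place $v_0\mid p$. The number of $\pi\in\cA(\h)$ such that $\rho_{\pi,\tilde v_0}$ satisfies $P$ is at most $CH^{\dd-1}(\log H)^C$.
\end{theorem}
\begin{proof}
\emph{Step 1: the hypersurface.} Let $\mathcal T$ be the reduced quotient of the $L\langle y/\varpi\rangle$-algebra generated by $R_\infty$ acting on $M_\h\otimes_{S_\infty}L\langle y/\varpi\rangle$. It is finite and torsion-free over $L\langle y/\varpi\rangle$, so it is an affinoid algebra of pure dimension $q$.

Some power $\mathfrak m^{j}$ of the maximal ideal of $R_\infty$ kills $\bar M$. By \eqref{eq:Mbar}, $\mathfrak m^jM_\h\subset(\varpi,y)M_\h$ for every $\h$. Hence the elements of $\mathfrak m$ are bounded by $r=|\varpi|^{1/j}$ on $\Sp\mathcal T$. This radius does not depend on $\h$. By (P5), we can apply Section \ref{s:local} to each $R_v$, with this $r$, at all points that factor through $\mathcal T$.

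Let $Z\subset(\Sp\mathcal T)_k$ be the reduced locus where $P$ holds at $v_0$. It is locally defined by one equation. We must bound the number of its points with $y=0$.

\emph{Step 2: the period map.} By Noether normalization, $R'$ is generated by finitely many elements $w_1,\dots,w_l$ as a module over a subring $\cO[[z_1,\dots,z_b]]$. Put $R_0=(\hot_vR_v)[[z]]$. Let $\cZ_{v_0}$ be the zero locus of $P$, and let $\cZ_v=\cP_k$ for $v\neq v_0$. By (P2), the variety
\[
\mathcal V=\prod_{v\mid p}\cZ_v\times\mathbf A^b
\]
has dimension at most $q-1$.

A Berkovich point $\xi$ of $Z$ gives a crystalline point with values in $\cH(\xi)$ at each $v$. Their period points, together with $z$, define a point $\eta\in\mathcal V^{\mathrm{an}}$. By Corollary \ref{cor:inj}, the map $R_0\to\cH(\xi)$ lands in $\cH(\eta)$ and depends only on $\eta$. Since $R_\infty$ and $k$ generate a dense subfield of $\cH(\xi)$, the points $\xi$ above $\eta$ correspond to distinct residue fields of $R_\infty\otimes_{R_0}\cH(\eta)$. Thus
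\begin{equation}\label{eq:fibers}
\sum_{\xi\mapsto\eta}[\cH(\xi):\cH(\eta)]\leq l .
\end{equation}

In particular, the residue field $\widetilde\cH(\xi)$ has transcendence degree at most $q-1$ over the residue field $\tilde k$. So no $\xi$ lies above the Gauss point of the $q$-dimensional polydisc. Therefore $Z$ is empty, in which case we are done, or has pure dimension $q-1$.

\emph{Step 3: residue degrees.} Choose $q-1$ general $\cO_k$-linear combinations $y'$ of the $y_i/\varpi$. Then $\cO(Z)$ is finite and torsion-free over $k\langle y'\rangle$. The latter ring is normal, so the number of points with $y'=0$ is at most the rank. By the Grauert--Remmert stability theorem \cite[5.3.2, Theorem 1]{BGR}, and because $|k^\times|$ is divisible, the rank equals
\begin{equation}\label{eq:rank}
\sum_\xi[\widetilde\cH(\xi):\tilde k(y')].
\end{equation}
From now on, $\xi$ runs over the finitely many points above the Gauss point of $k\langle y'\rangle$.

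\emph{Step 4: approximating $y'$.} Take $N=\lceil C\log H\rceil$, with $C$ so large that Theorem \ref{thm:approx} applies and $\eps^{1/4}<|\varpi|$.

The ring $R_v$ is topologically generated by the entries of the matrices $\rho_v(g)$, for $g$ in a fixed finite set. Truncating power series gives fixed polynomials $Y_i$ over $\cO$ such that $|y_i-Y_i(\rho_v(g),z,w)|<|\varpi|$ wherever $\mathfrak m$ is bounded by $r$. Similarly, truncate an equation of integral dependence for $w_j$. This gives a fixed monic polynomial $F_j$ over $\cO[z]$ with $|F_j(w_j)|<|\varpi|^{\deg F_j}$ at such points. So $F_j$ has a root $w_j^*$ with $|w^*_j-w_j|<|\varpi|$.

For each $\xi$, work over a completed algebraic closure of $\cH(\xi)$. Choose the roots $w_j^*$, and choose charts $c_v$ by Proposition \ref{prop:charts}(b). Group the $\xi$ according to the types of the $c_v$, and consider one group. Each of its members gives a point $\omega_\xi$ of
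\[
W=\prod_{v\mid p}W_{\nu_v}\times\{(z,w^*):F_j(w_j^*)=0\text{ for all }j\}.
\]
This set has finite fibers over $\mathcal V$, so its dimension is at most $q-1$.

Apply Theorem \ref{thm:approx} to the group, at each place. Substitute $Q_g/Q$ for $\rho_v(g)$, and $w^*$ for $w$, in the polynomials $Y_i$. Forming the same combinations as in Step 3, we obtain a rational map
\[
y^*:W\dashrightarrow\mathbf A^{q-1}\qquad\text{with}\qquad |y^*(\omega_\xi)-y'(\xi)|<1 .
\]
Its numerators and common denominator have degree at most $HN^C$ in $(\sigma_v)_v$, and at most $N^C$ in the other coordinates.

\emph{Step 5: comparing degrees.} The coordinates of $y^*(\omega_\xi)$ and $y'(\xi)$ have the same residues, and these are algebraically independent over $\tilde k$. Hence $\omega_\xi$ is a generic point of a component $W'$ of $W$ of dimension $q-1$, on which $y^*$ is dominant. It defines a valuation of $k(W')$ that extends the Gauss valuation of $k(y^*)$.

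The residue field of this valuation contains $\widetilde\cH(\eta)(y')$, which has index at most $l$ in $\widetilde\cH(\xi)$ by \eqref{eq:fibers}. The valuation determines $\eta$, so it arises from at most $l$ points $\xi$. In a finite field extension, the residue degrees of the extensions of a valuation sum to at most the degree. So our group contributes at most
\[
l^2\sum_{W'}\deg(y^*|_{W'})
\]
to \eqref{eq:rank}.

\emph{Step 6: B\'ezout's theorem.} Take the closure of $W'$ in a product of two projective spaces, with hyperplane classes $\mathsf h_1$ and $\mathsf h_2$. We use the first space for $(\sigma_v)_v$ and the second for the remaining coordinates. Then
\[
\deg(y^*|_{W'})\leq\bigl(HN^C\mathsf h_1+N^C\mathsf h_2\bigr)^{q-1}\cdot[\overline{W'}].
\]
By Proposition \ref{prop:charts}(a), the number of components and their multidegrees are bounded. By Proposition \ref{prop:charts}(c), $\mathsf h_1^i\cdot[\overline{W'}]=0$ for $i>\sum_vd(\nu_v)$. So the group contributes at most $N^C\prod_vH^{d(\nu_v)}$.

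By Lemma \ref{lem:pade}, at most $N^C$ groups have a given $(\nu_v)_v$. Summing with Proposition \ref{prop:charts}(d), we find that \eqref{eq:rank} is at most $N^CH^{\dd-1}$.
\end{proof}

\subsection{Non-critical points}
\begin{corollary}\label{cor:generic}
All but $O(H^{\dd-1}(\log H)^C)$ elements of $\cA(\h)$ are generic at $p$. The proportion of exceptions is $O(H^{-1}(\log H)^C)$ in $\bigcup_{H(\h)\leq H}\cA(\h)$. The same holds in each non-empty $\cA(\h)$ whose gaps are at least a fixed positive multiple of $H(\h)$.
\end{corollary}
\begin{proof}
Let $\phi_1,\dots,\phi_n$ be the eigenvalues of $A$, and let $\omega_i$ be the exterior product of the last $i$ columns of $a$. Define
\[
P(A,a)=\prod_{i\neq j}(\phi_i-p\phi_j)\cdot\prod_{i=1}^{n-1}\det\Bigl(\omega_i,\ (\wedge^iA)\omega_i,\ \dots,\ (\wedge^iA)^{\binom ni-1}\omega_i\Bigr)\cdot\operatorname{disc}(A).
\]
This polynomial is homogeneous in $A$ and has the required equivariance. If $A$ is diagonal, the $i$th determinant is the product of all the Pl\"ucker coordinates of $\omega_i$ with the Vandermonde determinant of the eigenvalues of $\wedge^iA$. So $P$ is non-zero, and it is a period relation.

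Suppose that $\rho_{\pi,\tilde v}$ does not satisfy $P$. Then each step of the Hodge filtration is transverse to every sum of Frobenius eigenlines of complementary dimension. So all refinements are non-critical. They are regular because each $\wedge^iA$ has distinct eigenvalues. They are regular generic because $H^2(\delta_i\delta_j^{-1})\neq0$, for parameters $\delta_i$ of the triangulation, would force two eigenvalues to have ratio $p$.

The first assertion now follows from Theorem \ref{thm:main}, applied at each $v$. The others follow from Proposition \ref{prop:lower}. For the union, note that a positive proportion of the weights with $H(\h)\leq H$ satisfy the congruence condition and have all gaps at least $H/n$.
\end{proof}

\begin{corollary}\label{cor:etale}
For all but $O(H^{\dd-1}(\log H)^C)$ elements $\pi\in\cA(\h)$, and for every refinement of $\pi$, the minimal eigenvariety of \cite[\S4.2]{Be} is smooth and \'etale over weight space at the corresponding point.
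\end{corollary}
\begin{proof}
Let $\pi$ be generic at $p$. The adjoint Selmer group $H^1_f(G_{F^+},\operatorname{ad}\rho_\pi)$ vanishes by \cite{Al}. By \cite[\S4.3]{Be}, the tangent space of the eigenvariety then embeds in the sum, over $v\mid p$, of the spaces of weakly-refined deformations modulo crystalline ones. At a non-critical regular generic refinement, a weakly-refined deformation with constant weights is crystalline \cite[\S3.3]{Be}. So the weight map is injective on tangent spaces. The eigenvariety is equidimensional, of the same dimension as the smooth weight space, and the result follows.
\end{proof}

We close with two remarks on the scope of the argument.

\begin{remark}
With no relation imposed, the proof of Theorem \ref{thm:main} gives $\#\cA(\h)\leq CH^{\dd}(\log H)^C$. By Proposition \ref{prop:lower}, this is the true order of magnitude up to the logarithm. We do not expect the exponent $\dd-1$ to be optimal for critical points. Our method does not decide whether an individual $\pi$ is critical, so the question of Coleman and Greenberg and its higher rank analogues remain open.
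\end{remark}

\begin{remark}
In the proof of Theorem \ref{thm:main}, the hypothesis on $\bar\rho$ serves to produce a family that is finite over a polydisc and has the dimension given in (P2). The hypothesis $n\geq3$ is used only in Lemma \ref{lem:slice}. We have not treated places with $F_v^+\neq\Q_p$.
\end{remark}

\end{document}
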